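\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathscr O}
\newcommand{\cU}{\mathscr U}
\newcommand{\cA}{\mathscr A}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\gen}{\mathbf{gen}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[The genus of a division algebra]{The genus of a division algebra over a finitely generated field, and Amitsur's theorem for maximal subfields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a finite-dimensional central division algebra over a finitely generated field $K$ that is not global. We prove that the genus of $D$ consists precisely of the generators of the cyclic group $\langle [D]\rangle\subset\Br(K)$. One case is left open: $K$ is the function field of a surface over a finite field, and its characteristic divides the degree of $D$. As a consequence, a quaternion division algebra over any finitely generated field of characteristic $\neq 2$ is determined by its maximal subfields.
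\end{abstract}

\maketitle

\section{Introduction}

For a central division algebra $D$ of degree $n$ over a field $K$, the genus $\gen(D)\subset \Br(K)$ consists of the classes of those central division $K$-algebras of degree $n$ whose maximal subfields are, up to $K$-isomorphism, the same as those of $D$. Chernousov, Rapinchuk and Rapinchuk \cite[Theorem 1.1]{CRR20} proved that this set is finite when $K$ is finitely generated. It always contains the generators of $\langle[D]\rangle$, since these have the same splitting fields as $D$. Our goal is to show that it contains nothing else.

Let $d$ denote the Kronecker dimension of $K$: its transcendence degree in positive characteristic, and one more than that in characteristic zero. Thus $d\geqslant 2$ unless $K$ is finite or global.

\begin{thm}\label{T:genus}
Let $K$ be a finitely generated field with $d\geqslant 2$, and let $D$ be a central division $K$-algebra of degree $n$. If $d=2$ and $\mathrm{char}\,K=p>0$, assume that $p\nmid n$. Then
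$$\gen(D)=\{\, i[D]\ \mid\ \gcd(i,n)=1\,\}.$$
In particular, $|\gen(D)|=\varphi(\exp D)$, where $\varphi$ is Euler's function.
\end{thm}

We derive this from a stronger statement. It says that the generic splitting field in Amitsur's theorem \cite{Am} can be replaced by the maximal subfields.

\begin{thm}\label{T:main}
Let $K$ and $n$ be as in Theorem \ref{T:genus}, and let $A$ be a central simple $K$-algebra of degree $n$. A class $\beta\in\Br(K)$ is split by every separable subfield of $A$ of degree $n$ if and only if $\beta\in\langle[A]\rangle$.
\end{thm}

\begin{cor}\label{C:quat}
Every quaternion division algebra over a finitely generated field of characteristic $\neq2$ has trivial genus. The same holds in characteristic $2$ if $d\neq2$.
\end{cor}

The corollary answers Question 8.8 of \cite{RR20}, which is recorded as open in the recent paper \cite{Tikh}. In characteristic $\ne 2$, it also settles the part of Problem 10.5 of \cite{ABGV} that concerns prime fields. Theorem \ref{T:genus} fails over number fields, where cubic algebras can have arbitrarily large genus \cite{CRR15}. It also fails over infinitely generated fields \cite{GS}, \cite{Meyer}. We have not been able to remove the restriction $p\nmid n$ when $d=2$; see Remark 5.2.

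The earlier results on the size of the genus rest mostly on the analysis of ramification. For $n$ prime to the characteristic, this gives $|\gen(D)|\leqslant|{}_n\Br(K)_V|\cdot\varphi(n)^s$, where $V$ is a suitable set of valuations, ${}_n\Br(K)_V$ is the unramified Brauer group, and $s$ is the number of places in $V$ where $D$ ramifies \cite{CRR13}, \cite{CRR16}. It also gives the triviality of the genus of quaternion algebras over special fields, such as rational function fields over number fields \cite{RR10}; see \cite{Sr} for refinements. Two results come closer to Theorem \ref{T:main}, both for $n$ prime to the characteristic. By \cite[Theorem 1.5]{CRR24}, an analogue of Theorem \ref{T:genus} holds for the group $\mathrm{SL}_{1,A}$ after adjoining $n-1$ variables to the field of definition. Also, the specialization theorem of Krashen, Lieblich and Shin \cite{KLS}, applied to the Severi--Brauer variety, gives Theorem \ref{T:main} in transcendence degree $\geqslant3$ with \emph{all} finite splitting fields in place of the maximal subfields.

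Our argument uses a global obstruction instead of ramification. Following \cite{CRR20}, we pass to a model $X$ of $K$ with trivial Picard group. On a curve $\Lambda\subset X$ over which it splits, an $n$-torsion Brauer class leaves a residual class in $\Pic(\Lambda)/n$. If the Brauer class is split by a cover of degree $n$ that is regular along $\Lambda$, then the residual class is a norm from that cover. In \S\ref{S:crit} we combine this with class field theory to obtain a criterion for non-splitting. The curves needed to apply it are constructed in \S\ref{S:tame} for $n$ prime to the characteristic, and in \S\ref{S:wild} for $n$ a power of the characteristic. The remaining assertions are derived in \S\ref{S:end}.

Several ideas come from elsewhere. Testing cohomology classes on curves is modeled on Wiesend's class field theory (see \cite{KS}). The use of auxiliary primes is modeled on Mazur and Rubin \cite{MR}. The local difficulty that arises for $d=2$ is a form of Saltman's ``hot points'' \cite{Salt}, and we remove it by a root number argument in the spirit of Hecke's theorem on the different.

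\section{A criterion for non-splitting}\label{S:crit}

\noindent{\bf 1. Reductions.} A \emph{maximal subfield} of $A$ will mean a subfield of degree $n$. Separable ones exist. Indeed, spread $A$ out to an Azumaya algebra over a model of $K$, and lift a matrix with irreducible characteristic polynomial from the fiber at a closed point. Every maximal subfield splits $\alpha:=[A]$. So, to prove Theorem \ref{T:main}, we fix $\beta\notin\langle\alpha\rangle$ and look for a separable maximal subfield that does not split $\beta$.

If $n\beta\neq0$, any one will do. Otherwise, let $A=\bigotimes A_\ell$ and $\beta=\sum\beta_\ell$ be the primary decompositions, and choose $\ell$ with $\beta_\ell\notin\langle[A_\ell]\rangle$. Suppose a separable maximal subfield $L_\ell\subset A_\ell$ does not split $\beta_\ell$. Its tensor product with separable maximal subfields of the other factors has degree prime to $\ell$ over $L_\ell$, and hence does not split $\beta$. We therefore assume from now on that $n=\ell^r>1$ is a prime power and that $n\beta=0$.

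Choose a regular finitely generated domain $R$ with fraction field $K$, such that $A$ extends to an Azumaya $R$-algebra $\cA$ and $\beta\in\Br(R)$. The class group of $R$ is finitely generated \cite{Kahn}. So, after inverting an element as in \cite[\S2]{CRR20}, we may assume that $X=\Spec R$ has $\Pic(X)=0$. This property passes to all open subsets, and we shrink $X$ freely. Note that $\dim X=d$.

We write $H^i(S)$ for the flat cohomology group $H^i(S,\mu_n)$. Then $H^2(X)={}_n\Br(X)\subset\Br(K)$, and we regard $\alpha,\beta$ as elements of $H^2(X)$. The pullback of $\delta\in H^2(X)$ to an $X$-scheme $S$ is denoted $\delta_S\in H^2(S)$. It may be nonzero even when its image in $\Br(S)$ vanishes. We put $\Delta=\beta+\langle\alpha\rangle$, a finite set of nonzero classes.

\vskip2mm
\noindent{\bf 2. Test curves.} A \emph{test curve} is a reduced locally closed curve $\Lambda=Z\cup C\subset X$ with two irreducible components, both regular, such that $\alpha$ and $\beta$ vanish in $H^2(Z)$ and in $H^2(C)$. Let $\Sigma=Z\cap C$ be the scheme-theoretic intersection. The exact sequence of \'etale sheaves $1\to\mathbb G_{m,\Lambda}\to\mathbb G_{m,Z}\times\mathbb G_{m,C}\to\mathbb G_{m,\Sigma}\to1$ yields
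\begin{equation}\label{E:MV}
H^1(Z)\oplus H^1(C)\longrightarrow\cO(\Sigma)^\times/n\stackrel{\partial}{\longrightarrow}H^2(\Lambda)\longrightarrow H^2(Z)\oplus H^2(C).
\end{equation}
Up to sign, $\partial$ is the map to $\Pic(\Lambda)/n\subset H^2(\Lambda)$ given by gluing trivial line bundles. In particular, $\alpha_\Lambda$ and $\beta_\Lambda$ lie in $\mathrm{Im}\,\partial\subset\Pic(\Lambda)/n$.

The function fields of $Z$ and $C$ are global, and $\Pic(\Lambda)$ is a quotient of the product of their idele class groups. By class field theory, a character $\chi\colon\Pic(\Lambda)\to\Z/n$ therefore gives $\Z/n$-valued Galois characters $\psi_Z$, $\psi_C$ of these fields. The character $\psi_Z$ has the following properties, and likewise for $\psi_C$:
\begin{itemize}
\item it is locally trivial at all places not on $Z$, including the archimedean ones;
\item it is unramified at every $x\in Z\setminus\Sigma$, with $\psi_Z(\mathrm{Frob}_x)=\chi([x])$;
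\item on the local units at $x\in\Sigma$, it is given up to sign by reduction to $\cO_{\Sigma,x}^\times$ followed by $\chi\circ\partial$.
\end{itemize}
We let $E_Z$ and $E_C$ denote the corresponding Galois algebras of degree $n$.

\begin{prop}\label{P:crit}
Let $\Lambda$ be a test curve, and let $\chi\colon\Pic(\Lambda)\to\Z/n$ be a character such that $\chi\circ\partial$ is surjective and $\chi(\alpha_\Lambda)=0\neq\chi(\beta_\Lambda)$. If $d=2$, assume in addition that $\Sigma$ is reduced, and that at every $x\in\Sigma$ we have $|\kappa(x)|\geqslant n$ and the algebras $E_Z$, $E_C$ have the same ramification index and residue degree. Then some separable maximal subfield of $A$ does not split $\beta$.
\end{prop}

\begin{proof}
The closure of $\Lambda$ has finite Picard group, so every finite set of its closed points is the zero set of a function. After shrinking $X$, we may therefore assume that $\Lambda$ is closed, with ideal $I\subset R$.

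\emph{Step 1: a cover of $\Lambda$.} We choose generators $\theta_Z$ of $E_Z$ and $\theta_C$ of $E_C$, integral over $Z$ and $C$, whose characteristic polynomials agree on $\Sigma$.

If $d\geqslant3$, we multiply arbitrary integral generators by nonzero functions vanishing on $\Sigma$. If $d=2$, the fibers at $x\in\Sigma$ of the integral closures of $\cO(Z)$ in $E_Z$ and of $\cO(C)$ in $E_C$ are isomorphic $\kappa(x)$-algebras. They are monogenic since $|\kappa(x)|\geqslant n$. We lift a common generator for each $x$. Then $\cO(Z)[\theta_Z]$ is regular above $\Sigma$.

In both cases the two polynomials glue to a monic $f_\Lambda\in\cO(\Lambda)[y]$ of degree $n$. Put $Y_\Lambda=\Spec\cO(\Lambda)[y]/(f_\Lambda)$.

\emph{Step 2: the image $N$ of the norm map $\Pic(Y_\Lambda)\to\Pic(\Lambda)$ equals $\ker\chi$.} The group $\Pic(Y_\Lambda)$ is generated by the closed points of any dense open set of regular points. So $N$ is generated by the classes $m_x[x]$, where $x$ runs over almost all closed points of $\Lambda$ and $m_x$ is the order of $\chi([x])$. Hence $n\Pic(\Lambda)\subset N\subset\ker\chi$.

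Let $\chi'\colon\Pic(\Lambda)\to\Z/n$ vanish on $N$. By Chebotarev's theorem, its Galois characters vanish on $\ker\psi_Z$ and $\ker\psi_C$. They are thus of the form $i\psi_Z$ and $j\psi_C$. Evaluating on units at $\Sigma$, we get $i\,\chi\circ\partial=\chi'\circ\partial=j\,\chi\circ\partial$. So $i=j$ in $\Z/n$ and $\chi'=i\chi$, as required.

\emph{Step 3: a subfield of $A$.} We have $\cA|_\Lambda=\mathrm{End}(M)$ for a vector bundle $M$ of rank $n$, and $[\det M]=\pm\alpha_\Lambda$ in $\Pic(\Lambda)/n$. By Step 2, $\det M$ is the norm of a line bundle on $Y_\Lambda$. The direct image of this line bundle has rank $n$ and determinant $\det M$. It is therefore isomorphic to $M$, since $\Lambda$ is affine of dimension one \cite{Serre-P}. Multiplication by $y$ now gives $\theta_\Lambda\in\cA|_\Lambda$ with characteristic polynomial $f_\Lambda$, and $\theta_\Lambda$ is a cyclic matrix at every point.

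For a lift $\theta\in\cA$ with reduced characteristic polynomial $f$, put $Y=\Spec R[y]/(f)$. We claim that $\theta$ can be chosen so that $Y$ is regular above $\Lambda$. Regularity at a point is automatic if the restriction of $Y$ to one of the regular curves $Z$, $C$ is regular there. This leaves finitely many $x\in\Lambda$, and when $d=2$ none of them lies in $\Sigma$. The embedding dimension of $\Lambda$ is $1$ off $\Sigma$ and at most $2$ on $\Sigma$. So, for each remaining $x$, there is $g\in I$ with $g\notin\mathfrak m_x^2$.

The differential of the characteristic polynomial at a cyclic matrix is surjective. Hence, replacing $\theta$ by $\theta+g\eta$ with $\eta\in\cA$, we can change $f$ modulo $\mathfrak m_x^2$ to $f+gh$, for any $h\in\kappa(x)[y]$ of degree $<n$. Let $\mathfrak n\subset R[y]$ be a point of $Y$ above $x$. As $g\notin\mathfrak n^2$, at most one value of $h$ at $\mathfrak n$ gives $f+gh\in\mathfrak n^2$. By the Chinese Remainder Theorem, we can avoid these values for all $\mathfrak n$ and all $x$ at once. At the same time we can make $f$ irreducible at some closed point outside $\Lambda$. This proves the claim, and $L=K[\theta]$ is a separable maximal subfield of $A$.

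\emph{Step 4: $L$ does not split $\beta$.} Suppose it does. Remove from $X$ the image of the singular locus of $Y$, which is closed and disjoint from $\Lambda$. Then $Y$ is regular, so $\beta$ vanishes in $\Br(Y)$. We have a commutative diagram of flat sheaves with exact rows
$$\begin{array}{ccccccccc}
1&\to&\mu_n&\to&\Gm&\stackrel{n}{\to}&\Gm&\to&1\\
&&\downarrow&&\downarrow&&\|&&\\
1&\to&\mathscr N&\to&\mathrm R_{Y/X}\Gm&\stackrel{\mathrm{Nm}}{\to}&\Gm&\to&1.
\end{array}$$
The image of $\beta$ in $H^2(X,\mathscr N)$ dies in $H^2(X,\mathrm R_{Y/X}\Gm)=\Br(Y)$. It therefore comes from $\Pic(X)=0$, and so vanishes. Now restrict to $\Lambda$. A line bundle representing $\beta_\Lambda$ has trivial boundary in $H^2(\Lambda,\mathscr N)$, and is thus a norm from $Y_\Lambda$. By Step 2, $\chi(\beta_\Lambda)=0$, a contradiction.
\end{proof}

\noindent{\bf 3. Two standard facts.} We will use the following.

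\vskip1mm
(H) For a global field $k$ and a finite set $S$ of its places, every separable Hilbert subset of $k^e$ is dense in $\prod_{v\in S}k_v^e$ (see \cite{FJ}).

\vskip1mm
(F) Let $\cU\to T$ be a smooth affine relative curve over an integral scheme of finite type over $\Z$. Suppose that $n$ is invertible on $T$ or is a power of its characteristic. Then $H^1$ of the geometric generic fiber is finite. After shrinking $T$, its elements are defined over a finite cover of $T$ and specialize bijectively onto $H^1$ of every geometric fiber.

\vskip1mm
For (F), note that a nontrivial torsor stays nontrivial on a general fiber. The order of the group is determined by the genera (respectively, the $p$-ranks) of the components and their numbers of points at infinity, and these are generically constant.

\section{Proof of Theorem \ref{T:main}: degree prime to the characteristic}\label{S:tame}

In this section $n$ is invertible in $K$.

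\vskip2mm
\noindent{\bf 1. Passing to a curve over a global field.}

\begin{lemma}\label{L:curve}
There exist a global field $k$, the spectrum $B$ of a ring of $S$-integers of $k$, a smooth affine curve $\cU\to B$ with geometrically integral fibers, and an immersion $\cU\to X$, such that the generic fiber $U$ satisfies $\delta_U\neq0$ for all $\delta\in\Delta$. If $d=2$, the immersion is open.
\end{lemma}

\begin{proof}
The field $K$ is a regular extension of some global field $k$. By the Matsusaka--Zariski theorem \cite[\S10.5]{FJ}, it is also regular over a rational function field $k(T)=k(t_1,\dots,t_e)$ with $e=d-2$. If $e=0$, we take a suitable open subset of $X$.

Let $e>0$. We shrink $X$ so that it is smooth over $\mathbb A^e_B$, and we take for $U$ the fiber over a suitable $t\in k^e$. Let $U_\eta$ be the generic fiber, and let $P$ be $H^1$ of the geometric generic fiber. There is an exact sequence
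$$H^0(k(T),P)\stackrel{d_2}{\longrightarrow}{}_n\Br(k(T))\longrightarrow H^2(U_\eta)\longrightarrow H^1(k(T),P).$$
It spreads out over a dense open subset of $\mathbb A^e_k$, compatibly with specialization. For $t$ in a suitable Hilbert set, the invariants of $P$ do not change under specialization, and the nonzero images in $H^1(k(T),P)$ of elements of $\Delta$ remain nonzero. Any other $\delta\in\Delta$ comes from some $\delta_0\in\Br(k(T))$. It specializes to zero only if one of the finitely many nonzero classes $\delta_0-d_2(u)$, $u\in H^0(k(T),P)$, does.

By (H), it remains to prove the following, which is an argument of Harari \cite[Th\'eor\`eme 2.1.1]{Har} (cf.\ also \cite{FSS}). If $\epsilon\in{}_n\Br(k(T))$ is nonconstant, then for infinitely many places $v$ the set of $t\in k_v^e$ with $\epsilon(t)\neq0$ has nonempty interior.

Such an $\epsilon$ has a nonzero residue $\nu$ along some irreducible hypersurface $h=0$. Apply Chebotarev's theorem \cite{Serre-Z} to a dense regular open part of this hypersurface over $B$. It gives closed points $y$, above infinitely many places $v$, with $\nu(\mathrm{Frob}_y)\neq0$. We may take $\kappa(y)=\kappa(v)$, since the other points have density zero. As $h\notin\mathfrak m_y^2$, the set of $t\in\cO_v^e$ that reduce to $y$ and satisfy $v(h(t))=1$ is nonempty and open. For these $t$, the residue of $\epsilon(t)$ at $v$ is $\nu(\mathrm{Frob}_y)\neq0$.
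\end{proof}

\noindent{\bf 2. The horizontal curve.} Since $H^2(U_{\bar k})=0$, we can fix a finite Galois extension $k'/k$ containing $\mu_n$ such that $\alpha,\beta$ vanish in $H^2(U_{k'})$. We may also assume that $H^1(U_{\bar k})$ is generated by the images of classes $a_1,\dots,a_s\in H^1(U_{k'})$. Put $\Gamma=\mathrm{Gal}(k^{\rm sep}/k')$.

\begin{lemma}\label{L:z}
There is a closed point $z\in U$, whose residue field $F$ is separable over $k$ of degree $m\geqslant8$ divisible by $n$, such that:

{\rm (a)} $\alpha_z=\beta_z=0$;

{\rm (b)} $\Gamma$ acts $6$-transitively on $\Omega=z(k^{\rm sep})$, so that $F'=F\otimes_kk'$ is a field;

{\rm (c)} the restriction map $H^1(U_{k'})\to F'^\times/n$ is injective.
\end{lemma}

\begin{proof}
Choose a separable closed point $z_0\in U$ whose residue field contains $k'$. For instance, take a point at which an \'etale coordinate has as its value a generator of $k'/k$. Both $\alpha$ and $\beta$ split over the completion of $k(U)$ at $z_0$. Approximating the companion matrix of a separable Eisenstein polynomial, we find a separable splitting field of $\alpha$ over $k(U)$ that is totally ramified at $z_0$. Repeating this for $\beta$, we obtain a smooth curve $W$ and a generically \'etale map $W\to U$ with $\alpha_W=\beta_W=0$, whose function field extension is totally ramified at $z_0$. Total ramification implies that $W$ is geometrically integral and that $H^1(U_{\bar k})\to\bar k(W)^\times/n$ is injective.

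On the regular projective model of $W$, take a line bundle of large degree $m$ divisible by $n$. A general section $h$ has $m$ simple zeros, all in $W$, with distinct images in $U$. For $j\leqslant6$, consider the variety of tuples $(h,w_1,\dots,w_j)$, where the $w_i$ are distinct zeros of $h$. By Riemann--Roch it is a vector bundle over an open subset of $W^j$, and so it is geometrically irreducible. Furthermore, if $a\in H^1(U_{k'})$ has nonzero image in $H^1(U_{\bar k})$, then $a(w_1)/a(w_2)$ is not an $n$th power in the function field of this variety for $j=2$. There are only finitely many such ratios modulo $n$th powers.

By Hilbert's irreducibility theorem, these properties persist over $k'$ for some $k$-rational section $h$. Let $z$ be the image of its zero scheme. Then (a) and (b) hold, and the kernel in (c) consists of constants $c\in k'^\times/n$. For such a $c$, the field $k'(c^{1/n})$ is a Galois subextension of $F'/k'$. It is trivial by (b).
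\end{proof}

We write $H^i(U,z)$ for relative cohomology, and $\partial'$ for its boundary maps. By (a), the classes $\alpha_U,\beta_U$ lift to $\tilde\alpha,\tilde\beta\in H^2(U,z)$. Over $k'$, these lifts become $\partial'u_\alpha$ and $\partial'u_\beta$ for some $u_\alpha,u_\beta\in F'^\times/n$.

We now shrink $B$ once and for all. We require that $n$ be invertible on $B$, that $k'$ be unramified over $B$, and that the closure $Z$ of $z$ in $\cU$ be finite \'etale over $B$. We also require that all the classes and relations above extend to the models, and that (F) hold for $\cU\to B$. Finally, we require that $\Pic(B)=0$, and that a fixed nontrivial character $\Psi$ of the adeles of $k$ modulo $k$ have level zero at all points of $B$. Here level zero at $v$ means trivial on $\cO_v$ but not on $\mathfrak m_v^{-1}$.

Let $V\subset F'^\times/n$ be the finite subgroup generated by $u_\alpha$, by the restrictions of the $a_i$, and by the image of $H^1(Z)$.

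\begin{lemma}\label{L:V}
$u_\beta\notin V\cdot k'^\times$.
\end{lemma}

\begin{proof}
Suppose the contrary. Since $\partial'$ kills $H^1(U_{k'})$, there are $i\in\Z$ and $t\in H^1(z)$ such that $\tilde\beta-i\tilde\alpha-\partial't$ dies over $k'$. By (b) and (c), the groups $H^0(U_{k'},z_{k'})$ and $H^1(U_{k'},z_{k'})$ vanish. The Hochschild--Serre spectral sequence then shows that $H^2(U,z)\to H^2(U_{k'},z_{k'})$ is injective. Hence $(\beta-i\alpha)_U=0$, contrary to Lemma \ref{L:curve}.
\end{proof}

\noindent{\bf 3. A family of characters.} We view $u\in F'$ as a $\Gamma$-equivariant function on $\Omega$. Fix distinct points $w_1,w_2,w_3\in\Omega$, and define $\lambda\colon\Omega\to\Z$ by
$$\lambda(w_1)=\lambda(w_2)=2,\qquad\lambda(w_3)=-1,\qquad\lambda(w)=1\ \text{ otherwise}.$$
Note that $\sum\lambda(w)=m\equiv0\pmod n$. Let $\Gamma_\lambda$ be the stabilizer of $\lambda$ in $\Gamma$. For $u\in F'^\times$, the element
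$$\prod_{w\in\Omega}u(w)^{\lambda(w)}=N_{F'/k'}(u)\cdot u(w_1)\,u(w_2)\,u(w_3)^{-2}$$
is fixed by $\Gamma_\lambda$. Let $e(u)\colon\Gamma_\lambda\to\mu_n$ be its Kummer character. The map $u\mapsto e(u)$ is a homomorphism that kills $k'^\times F'^{\times n}$.

\begin{lemma}\label{L:e}
If $e(u)$ is trivial on the pointwise stabilizer of $w_1,w_2,w_3$, then $u\in k'^\times F'^{\times n}$.
\end{lemma}

\begin{proof}
By $3$-transitivity, the hypothesis holds for every triple of distinct points. Compare the triples $(w,w_2,w_3)$ and $(w',w_2,w_3)$. We find that the Kummer character of $u(w)/u(w')$, defined on the stabilizer $\Gamma_{w,w'}$, is trivial on the stabilizer of any two further points.

These stabilizers generate $\Gamma_{w,w'}$. Indeed, let $g\in\Gamma_{w,w'}$. Choose a pair $\pi$ of further points, and another such pair $\pi'$ disjoint from $\pi$ and $g\pi$. By $6$-transitivity, some $g'\in\Gamma_{w,w'}$ fixes $\pi'$ pointwise and agrees with $g$ on $\pi$. Then $g=g'\cdot(g'^{-1}g)$.

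So, using $2$-transitivity, we obtain an equivariant function $\gamma$ on pairs of distinct points with $\gamma(w,w')^n=u(w)/u(w')$. On triples of distinct points, $\gamma(w,w')\gamma(w',w'')\gamma(w,w'')^{-1}$ takes values in $\mu_n\subset k'$. It is therefore a constant $\zeta$, by $3$-transitivity. Replacing $\gamma$ by $\gamma/\zeta$, we may assume that $\zeta=1$. It follows that $\gamma(w,w')\gamma(w',w)=1$. If we set $\gamma(w,w)=1$, then $\gamma$ becomes a descent cocycle in $(F'\otimes_{k'}F')^\times$. By Hilbert's Theorem 90, $\gamma(w,w')=v(w)/v(w')$ for some $v\in F'^\times$. Then $u/v^n\in k'^\times$.
\end{proof}

Let $\Gamma_0\subset\Gamma_\lambda$ be the intersection of the kernels of the $e(v)$, $v\in V$. Every character $\Gamma_\lambda\to\mu_n$ that is trivial on $\Gamma_0$ belongs to $e(V)$. By Lemmas \ref{L:V} and \ref{L:e}, the character $e(u_\beta)$ is therefore nontrivial on $\Gamma_0$.

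The sign character $\varepsilon$ of the action of $\Gamma_\lambda$ on $\{w_1,w_2\}$ is also nontrivial on $\Gamma_0$. For odd $n$, this is because $[\Gamma_\lambda:\Gamma_0]$ is odd. For even $n$, an equality $\varepsilon=e(v)$ would give $v\in k'^\times F'^{\times n}$ by Lemma \ref{L:e}. Then $\varepsilon=1$, contrary to (b).

A group is not the union of two proper subgroups. So there is $g\in\Gamma_\lambda$ such that
\begin{equation}\label{E:g}
e(v)(g)=1\ \text{ for all }v\in V,\qquad e(u_\beta)(g)\neq1,\qquad gw_1=w_2.
\end{equation}

\noindent{\bf 4. The vertical curve.} Fix a finite Galois extension of $k$ that contains $k'$, the conjugates of $F$, and the radicals defining $e(V)$ and $e(u_\beta)$. By Chebotarev's theorem, it has an unramified prime with Frobenius $g$ lying above some $b\in B$. Then $b$ splits completely in $k'$. We use the chosen prime to identify the fiber $C=\cU_b$ with a fiber of the model of $U_{k'}$. In particular, $\alpha_C=\beta_C=0$, and $\Lambda=Z\cup C$ is a test curve.

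The scheme $\Sigma$ is reduced, and its points correspond to the orbits of $g$ on $\Omega$. So $\lambda$ is a function on $\Sigma$, and it takes the value $2$ at exactly one point $x_0$, corresponding to $\{w_1,w_2\}$. Put $q=|\kappa(b)|\equiv1\pmod n$, and define
$$\rho\colon\cO(\Sigma)^\times\to\mu_n\simeq\Z/n,\qquad\rho(u)=\prod_{x\in\Sigma}N_{\kappa(x)/\kappa(b)}(u(x))^{\lambda(x)(q-1)/n}.$$
This map is surjective because $\lambda(w_3)=-1$. For $u\in V$ and for $u=u_\beta$, we have $\rho(u|_\Sigma)=e(u)(g)$ by the definition of the power residue symbol.

By (F), the group $H^1(C)$ is generated by the constants and the $a_i$. The constants are killed by $\rho$ because $n\mid m$. So \eqref{E:g} shows that $\rho$ kills the images of $H^1(Z)$ and $H^1(C)$. By \eqref{E:MV}, we can write $\rho=\chi\circ\partial$ for some character $\chi\colon\Pic(\Lambda)\to\Z/n$.

Restricting $\tilde\alpha$ and $\tilde\beta$ to $H^2(\Lambda,Z)=H^2(C,\Sigma)$, we see that $\alpha_\Lambda=\pm\partial(u_\alpha|_\Sigma)$ and $\beta_\Lambda=\pm\partial(u_\beta|_\Sigma)$. Thus $\chi(\alpha_\Lambda)=0\neq\chi(\beta_\Lambda)$. If $d\geqslant3$, Proposition \ref{P:crit} now finishes the proof.

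\vskip2mm
\noindent{\bf 5. The case $d=2$.} We must compare $E_Z$ and $E_C$ at the points of $\Sigma$. Both are totally ramified at $x$ whenever $\lambda(x)$ is prime to $n$. This covers all points if $n$ is odd, and all points except $x_0$ if $n=2^r$.

So let $n=2^r$, and regard $\phi_Z=\frac n2\psi_Z$ and $\phi_C=\frac n2\psi_C$ as characters with values $\pm1$. They are tamely ramified at the points of $\Sigma\setminus\{x_0\}$ and unramified at $x_0$. Both algebras have ramification index $n/2$ at $x_0$. Their residue degree there is $1$ or $2$ according as the value of the corresponding $\phi$ at $\mathrm{Frob}_{x_0}$ is $1$ or $-1$. So the following lemma completes the proof.

\begin{lemma}
$\phi_Z(\mathrm{Frob}_{x_0})=\phi_C(\mathrm{Frob}_{x_0})$.
\end{lemma}

\begin{proof}
We use the following facts about a character $\phi$ of order at most $2$ of a global field (see \cite[\S3]{Tate}). The product of its local root numbers, taken with respect to any nontrivial global additive character, is $1$. The local root number at $x$ is $1$ if $\phi$ is locally trivial, and also if $\phi$ is unramified and the additive character has level zero. Suppose instead that the additive character is trivial on $\mathfrak m_x$ and induces a nontrivial character $\xi$ of $\kappa(x)$. Then the local root number is $\phi(\mathrm{Frob}_x)$ if $\phi$ is unramified. If $\phi$ is tamely ramified, it is
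$$G(\xi)=|\kappa(x)|^{-1/2}\sum_{a\in\kappa(x)^\times}\eta_x(a)\xi(a),$$
where $\eta_x$ is the quadratic residue character.

Let $\varpi$ generate the ideal of $b$. The map $a\mapsto\Psi_b(a/\varpi)$ induces a nontrivial character $\xi_b$ of $\kappa(b)$. Put $\xi_x=\xi_b\circ\mathrm{Tr}_{\kappa(x)/\kappa(b)}$ for $x\in\Sigma$. On $F$, we use the additive character $a\mapsto\Psi(\mathrm{Tr}_{F/k}(a)/\varpi)$. It has level zero on $Z\setminus\Sigma$ and induces $\xi_x$ at $x\in\Sigma$. As $\phi_Z$ is locally trivial at the places not on $Z$, we get
$$\phi_Z(\mathrm{Frob}_{x_0})\prod_{x\in\Sigma\setminus\{x_0\}}G(\xi_x)=1.$$

Since $\cU$ is open in $X$, we have $\Pic(\cU)=0$. So the line bundle $\Omega^1_{\cU/B}(Z)$ has a generator $\omega$, and the residue of $\omega$ along $Z$ is a unit $c\in\cO(Z)^\times$. On the function field of $C$, we use the additive character with local components $a\mapsto\xi_b(\mathrm{Tr}\,\mathrm{Res}(a\,\omega|_C))$. It has level zero on $C\setminus\Sigma$ and induces $a\mapsto\xi_x(c(x)a)$ at $x\in\Sigma$. Hence
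$$\phi_C(\mathrm{Frob}_{x_0})\prod_{x\in\Sigma\setminus\{x_0\}}\eta_x(c(x))\,G(\xi_x)=1.$$
Finally, $\lambda$ is even at $x_0$ and odd elsewhere. So $\prod_{x\neq x_0}\eta_x(c(x))=\rho(c)^{n/2}$, with $\rho$ taken to be $\mu_n$-valued. This equals $1$ because $\rho$ kills $H^1(Z)$.
\end{proof}

\section{Proof of Theorem \ref{T:main}: degree a power of the characteristic}\label{S:wild}

Now let $\mathrm{char}\,K=p$, $n=p^r$ and $d\geqslant3$. Here \eqref{E:MV} gives nothing when $\Sigma$ is reduced, so we will make $Z$ and $C$ tangent.

Let $\F_q$ be the field of constants of $K$. After shrinking $X$, we have \'etale coordinates $x,y_2,\dots,y_d$ on $X$. We also have a finite \'etale Galois cover $X'\to X$, with group $G$, such that $\alpha_{X'}=\beta_{X'}=0$. For an $X$-scheme $S$, put $S'=S\times_XX'$.

If $S$ is reduced, then $H^0(S')=0$. So the Hochschild--Serre spectral sequence identifies the kernel of $H^2(S)\to H^2(S')$ with $H^1(G,H^1(S'))$. Represent each $\delta\in\Delta$ by a cocycle $c_\sigma\in H^1(X')$, $\sigma\in G$, and put
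$$\mathscr T_\delta(S)=\{\tau\in H^1(S')\ \mid\ \sigma\tau-\tau=c_\sigma\ \text{ for all }\sigma\in G\}.$$
For reduced $S$, we then have $\delta_S=0$ if and only if $\mathscr T_\delta(S)\neq\emptyset$.

\vskip2mm
\noindent{\bf 1. A family of curves.}

\begin{lemma}\label{L:Q}
Let $E$ be a field of characteristic $p$, let $x,y\in E$ be $p$-independent, and let $N>1$ be a power of $p$. For the surface
$$Q\colon\ \gamma_0^N+x\gamma_1^N+y\gamma_2^N+xy\gamma_3^N=0$$
in $\mathbb P^3_E$, the map $\Br(E)\to\Br(E(Q))$ is injective.
\end{lemma}

\begin{proof}
Let $\tilde Q=Q\otimes_E E^{\rm sep}$; it is integral. In the chart $\gamma_3=1$, its equation reads $uv=w^N$, where
$$u=x+\gamma_2^N,\qquad v=y+\gamma_1^N,\qquad w=\gamma_1\gamma_2-\gamma_0.$$
Applying the derivations $\partial/\partial x$ and $\partial/\partial y$ of $E^{\rm sep}$ to the equation, we see that $\tilde Q$ is regular away from the point $u=v=w=0$. In particular it is normal.

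At that point, $u,v,w$ are regular parameters of $\mathbb P^3$. So the completed local ring is $\kappa[[u,v,w]]/(uv-w^N)$, where $\kappa$ is the residue field. Its class group is generated by the ideal $(u,w)$ (cf.\ \cite{Lip}), and the class group of the local ring itself injects into it.

Next, $\Pic(\tilde Q)$ injects into $\Pic(Q\otimes\bar E)$. The scheme $Q\otimes\bar E$ is an $N$-fold plane. Since $H^1(\mathbb P^2,\cO(-i))=0$ for all $i$, its Picard group injects into $\Pic(\mathbb P^2)$. Hence $\Pic(\tilde Q)$ is generated by $\cO(1)$.

Thus the class group of $\tilde Q$ is generated by $\cO(1)$ and the divisor $u=w=0$, and both are defined over $E$. Let $Q^\circ$ be the regular locus of $Q$. We have shown that $\Pic(Q^\circ)\to\Pic(\tilde Q^\circ)$ is surjective, and the global functions on $\tilde Q^\circ$ are constant. By Hochschild--Serre, $\Br(E)$ injects into $\Br(Q^\circ)\subset\Br(E(Q))$.
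\end{proof}

\begin{lemma}\label{L:fam}
There exist a dense open subset $B\subset\mathbb A^1_{\F_q}$, with function field $k$, and a closed subscheme $\cU\subset X\times B$, with generic fiber $U$, as follows. The map $\cU\to B$ is a smooth curve with geometrically integral fibers, and:

{\rm (a)} for $\delta\in\Delta$, no element of $\mathscr T_\delta(U_{\bar k})$ is fixed by $\mathrm{Aut}(\bar k/k)$;

{\rm (b)} $\cU\to X$ is an immersion on a dense open subset, and each closed point of $X$ lies on only finitely many of the curves $\cU_b$;

{\rm (c)} $\cU_b\to X$ is a closed immersion for all closed points $b$ outside a set of density zero.
\end{lemma}

\begin{proof}
Consider the family of curves in $X$ given by
\begin{equation}\label{E:Mob}
(x+c_i)\,y_i=a_ix+b_i\qquad(i=2,\dots,d),
\end{equation}
parametrized by $(a_i,b_i,c_i)\in T=\mathbb A^{3(d-1)}_{\F_q}$. Let $J$ be its generic member, over $k_T=\F_q(T)$. It is smooth. Passing through two points with distinct $x$-coordinates imposes independent linear conditions on the parameters. So $J\times_{k_T}J$ is irreducible, and $J$ is geometrically integral.

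The function field of $J\otimes k_T^{1/N}$ is obtained from $K$ by $d-1$ successive extensions of the type in Lemma \ref{L:Q}, using the pairs $(x,y_2),\dots,(x,y_d)$. The lemma applies at every step. Indeed, the step with $(x,y_i)$ imposes on the differentials a single relation, between $dx$ and $dy_i$, in which $dy_i$ occurs. So $x,y_{i+1},\dots,y_d$ remain $p$-independent.

Hence every $\delta\in\Delta$ is nonzero on $J$ over the perfect closure of $k_T$. Since $H^0(J'_{\bar k_T})=0$, Galois-invariant elements of $H^1(J'_{\bar k_T})$ descend to the perfect closure. So the finite set $\mathscr T_\delta(J_{\bar k_T})$ has no Galois-fixed element.

By (F) and (H), we can specialize the parameters to elements of $k=\F_q(w)$ so that the curve stays smooth and geometrically integral, (a) holds, and
$$(a_2,b_2,c_2)\equiv(w,1,0),\qquad(a_3,b_3,c_3)\equiv(0,1,w)\pmod{w^2}.$$
Property (a) passes to the subfield generated by the parameters. By L\"uroth's theorem, this subfield has a generator that is $\equiv w\pmod{w^2}$. So we may assume that the parameters generate $k$. Let $\cU$ be given by \eqref{E:Mob} over a small enough $B$.

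Suppose that the members with parameters $w$ and $w'$ meet. Then the two quadratic polynomials in $x$
$$(a_i(w)x+b_i(w))(x+c_i(w'))-(a_i(w')x+b_i(w'))(x+c_i(w)),\qquad i=2,3,$$
have a common root, so their resultant $\mathrm{Res}(w,w')$ vanishes. For $w'=w^{q^j}$ with $j\geqslant1$, these polynomials are congruent to $wx^2$ and $-w$ modulo $w^2$. Hence $\mathrm{Res}(w,w^{q^j})=w^4+O(w^5)\neq0$.

In particular, $\mathrm{Res}\neq0$. So the family has no base point, which gives the second assertion of (b). Moreover, the members that meet correspond to a set of pairs $(w,w')$ of dimension at most $1$. Apart from finitely many pairs, those with $w\neq w'$ meet in finite sets, because the parameters generate $k$. So $\cU\to X$ is generically injective. It is generically unramified since $da_2/dw\neq0$ at $w=0$. This proves (b).

Finally, $\cU_b\to X$ is a closed immersion if the members attached to the conjugates of $b$ are pairwise disjoint. If $b$ has degree $m$ and this fails, then $\mathrm{Res}(b,b^{q^j})=0$ for some $1\leqslant j\leqslant m/2$. There are only $O(q^{m/2})$ such $b$, which proves (c).
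\end{proof}

\noindent{\bf 2. The horizontal curve.} Choose a rational function $h$ on $U'$ such that $dh\neq0$, and $\sigma h\neq h$ for $\sigma\in G\setminus\{1\}$, on every component. Take a closed point $z_1\in U'$ with $h(z_1)^n=a$, where $a\in k\setminus k^p$. By varying $a$, we can make $z_1$ avoid any given finite set. In particular, we may assume that $h$ is \'etale at $z_1$ and that $\sigma h(z_1)\neq h(z_1)$ for $\sigma\neq1$.

Then $z_1\otimes\bar k$ is a disjoint union of copies of $\Spec\bar k[s]/(s^n)$. No $\sigma\neq1$ fixes $z_1$, because $a$ has only one $n$th root. So $z_1$ maps isomorphically onto its image $z\in U$, and $\alpha_z=\beta_z=0$. By Lemma \ref{L:fam}(b), we may assume that $\cU\to X$ is an immersion near $z$.

We may also assume that
\begin{equation}\label{E:inj}
H^1(U'_{\bar k})\longrightarrow H^1(z'_{\bar k})\quad\text{is injective.}
\end{equation}
Indeed, each of the finitely many nonzero classes is represented on some component by $f^{p^j}$, with $j<r$ and $df\neq0$. The scheme $z'_{\bar k}$ meets every component, and we make it avoid the zeros and poles of $f$ and $df$. The image of $f^{p^j}$ in $\bar k[s]/(s^n)$ is then nonconstant, whereas all $n$th powers in this ring are constant.

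Shrink $B$ so that the closure $Z$ of $z$ in $\cU$ is regular, finite over $B$ and immersed in $X$, and so that $\alpha_Z=\beta_Z=0$. The sets $\mathscr T_\delta(Z)\subset H^1(Z')$ are finite.

Let $t\in\mathscr T_\delta(Z)$ and $\tau\in\mathscr T_\delta(U_{\bar k})$. Their restrictions to $z'_{\bar k}$ are different. Otherwise, $\tau$ would be Galois-invariant by \eqref{E:inj}, contrary to Lemma \ref{L:fam}(a). So on some component, $t-\tau$ is represented by a nonconstant unit of $\bar k[s]/(s^n)$. This unit remains nonconstant after reduction at almost all places.

By (F) applied to $\cU'\to B$, for almost all $b$ every element of $\mathscr T_\delta(\cU_b)$ is geometrically the reduction of some $\tau$. We conclude that for almost all $b\in B$:
\begin{equation}\label{E:nomatch}
\text{no elements of $\mathscr T_\delta(Z)$ and $\mathscr T_\delta(\cU_b)$ agree on $(Z\times_Bb)'$}\qquad(\delta\in\Delta).
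\end{equation}

\noindent{\bf 3. The vertical curve.} Since $H^2(U_{\bar k})=0$, the classes $\alpha,\beta$ vanish on $U_{k_1}$ for some finite normal extension $k_1/k$. The points $b$ that have a place of relative degree one in $k_1$ form a set of positive density. Choose such a $b$ of large degree, satisfying Lemma \ref{L:fam}(c) and \eqref{E:nomatch}, and put $C=\cU_b\subset X$. Then $\alpha_C=\beta_C=0$. By Lemma \ref{L:fam}(b), we may assume that $C$ does not contain $Z$ and avoids the finitely many points of the closure of $Z$ in $X$ that are not in $Z$. Then $\Lambda=Z\cup C$ is a test curve, and $\Sigma$ contains $Z\times_Bb$.

By \eqref{E:nomatch}, we have $\mathscr T_\delta(\Lambda)=\emptyset$ for all $\delta\in\Delta$. In other words, $\beta_\Lambda\notin\langle\alpha_\Lambda\rangle$.

The ring $\cO(\Sigma)$ surjects onto $\kappa[s]/(s^n)$ for some field $\kappa\supset\kappa(b)$. The elements $(1+cs)^{n/p}$, $c\in\kappa$, of this ring are distinct modulo $n$th powers. So the subgroup of $(n/p)$th powers in $\cO(\Sigma)^\times/n$ has order at least $|\kappa(b)|$. On the other hand, by \eqref{E:MV} the preimage of $\langle\alpha_\Lambda,\beta_\Lambda\rangle$ under $\partial$ has order at most $n^2\,|H^1(Z)|\,|H^1(C)|$. By (F), this is bounded independently of $b$.

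So for $b$ of large degree, there is $u\in\cO(\Sigma)^\times$ such that $\partial u$ has order $n$ modulo $\langle\alpha_\Lambda,\beta_\Lambda\rangle$. We can then choose $\chi\colon\Pic(\Lambda)\to\Z/n$ with $\chi(\alpha_\Lambda)=0\neq\chi(\beta_\Lambda)$ and $\chi(\partial u)=1$. Since $d\geqslant3$, Proposition \ref{P:crit} applies. This completes the proof of Theorem \ref{T:main}. \hfill$\Box$

\section{The genus}\label{S:end}

\begin{proof}[Proof of Theorem \ref{T:genus} and Corollary \ref{C:quat}]
Let $[D']\in\gen(D)$. Every separable maximal subfield of either algebra splits the other. Applying Theorem \ref{T:main} twice, we get $\langle[D']\rangle=\langle[D]\rangle$. Conversely, generators of the same cyclic group have the same splitting fields, hence the same index and the same maximal subfields. Since $n$ and $\exp D$ have the same prime factors, the theorem follows.

The corollary is the case $n=2$ when $d\geqslant2$. Over global fields it follows from the Albert--Brauer--Hasse--Noether theorem (cf.\ \cite{CRR15}), and over finite fields it is vacuous.
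\end{proof}

\noindent{\bf Remark 5.1.} Under the hypotheses of Theorem \ref{T:genus}, two questions raised in \cite{CRR20} have positive answers. First, if $[D']\in\gen(D)$, then $\mathrm M_j(D)$ and $\mathrm M_j(D')$ have the same maximal subfields for all $j$ (footnote 1 of that paper). Second, if $D=D_1\otimes D_2$ with factors of coprime degrees and $[D_i']\in\gen(D_i)$, then $[D_1'\otimes D_2']\in\gen(D)$ (its Remark 2.2). In both cases, the algebras being compared generate the same subgroup of $\Br(K)$.

\vskip2mm
\noindent{\bf Remark 5.2.} Let $K$ be the function field of a surface over a finite field of characteristic $p$. Write $D=D_p\otimes D_0$, where $D_p$ has $p$-power degree and $D_0$ has degree prime to $p$. By Theorem \ref{T:genus} and \cite[Lemma 2.1]{CRR20}, every element of $\gen(D)$ is the sum of a generator of $\langle[D_0]\rangle$ and an element of $\gen(D_p)$. The latter set is finite by \cite{CRR20}, but our argument does not determine it. The assumption $d\geqslant3$ was used in \S\ref{S:wild} to keep conjugate members of the family \eqref{E:Mob} disjoint, and to apply Proposition \ref{P:crit} at points of tangency. We expect Theorems \ref{T:genus} and \ref{T:main} to hold in this case as well.

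\end{document}
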